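\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\rd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\sG}{\mathsf G}
\newcommand{\wt}{\widetilde}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
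\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}

\title{Extreme values for non-Hermitian dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a complex $N\times N$ matrix with i.i.d.\ entries evolve by the Ornstein--Uhlenbeck flow. We prove that the maximum over space and time of its centered log-determinant, minus $\log N-\frac38\log\log N$, converges in distribution. The limit is a Gumbel variable shifted by the logarithm of the mass of a critical chaos for the parabolic distance. This is the full Fyodorov--Hiary--Keating picture in dimension $2+1$, and it answers a question of Bourgade, Cipolloni and Huang. The proof rests on the fact that the critical weight is the polynomial $|\det|^4$, and on a coupling which turns a microscopic shift of the spectral parameter into an independent Gaussian perturbation.
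\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Extremes of log-determinants.}
Fyodorov, Hiary and Keating \cite{FHK} predicted that the log-determinant of a Haar unitary matrix has the extreme values of a branching random walk. Its maximum on the circle should be $\log N-\frac34\log\log N$ plus a randomly shifted Gumbel variable. The same behavior is expected whenever a random matrix produces a logarithmically correlated field.

A field of a new type was found by Bourgade, Cipolloni and Huang \cite{BCH}. Let
\begin{equation}\label{OU}
\rd X_t=\frac{\rd B_t}{\sqrt N}-\frac12X_t\,\rd t,\qquad \Psi_N(z,t)=\log|\det(X_t-z)|-\frac N2(|z|^2-1),
\end{equation}
where $B$ has independent standard complex Brownian entries. They proved that $\Psi_N$, tested against Laplacians of smooth functions, is asymptotically Gaussian. At equilibrium, in the unit disk $\mathbb D$, its covariance at time lag $\tau$ is $\frac14K$ with
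\[
K(z,w,\tau)=-\log\big((1-e^{-\tau})(1-|z|^2)+|z-e^{-\tau/2}w|^2\big).
\]
This is logarithmic in the parabolic distance $d=(|z-w|^2+\tau)^{1/2}$. They asked for the extreme statistics of this field. A central limit theorem cannot decide the question. The maximum is created in regions of size $N^{-1/2}$ in space and $N^{-1}$ in time, where the field is not Gaussian, and no determinantal structure is known for several times.

\subsection{Result.}
We obtain the leading order, the second order and the limit law.

\begin{theorem*}
Let \eqref{OU} be at equilibrium, $0<R<1$ and $T>0$. There is a random variable $Z\in(0,\infty)$ such that for every real $y$
\[
\lim_{N\to\infty}\P\Big(\max_{|z|\le R,\ 0\le t\le T}\Psi_N(z,t)\le\log N-\frac38\log\log N+y\Big)=\E\exp\big(-c_*e^{-4y}Z\big).
\]
Here $c_*$ is an absolute constant, and $Z$ is the mass of a critical Gaussian chaos with reference measure $(1-|z|^2)\rd z\,\rd t$.
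\end{theorem*}

The constants are those of a branching random walk with $N^2$ leaves and variance $\frac14\log N$. The weight $1-|z|^2$ is the local speed of the dynamics. Section \ref{s:main} defines $Z$ and gives a general statement, valid out of equilibrium and jointly for several regions.

\subsection{Related literature.}
For circular ensembles, the successive orders of the maximum were obtained in \cite{ABB,PZ1,CMN}, and convergence in law in \cite{PZ2}; see also \cite{LNPZ}. For non-Hermitian matrices at a fixed time, the leading order $\frac1{\sqrt2}\log N$ is due to Lambert \cite{Lam} in the Ginibre case and to Cipolloni and Landon \cite{CL1} for i.i.d.\ entries. These are the results closest to ours. Multiplicative chaos at a fixed time is treated in \cite{BDHK,CL2,CFG}. For unitary Brownian motion, where the relevant distance is Euclidean, a space-time chaos was obtained in \cite{BF}. To our knowledge, even the leading order of the space-time maximum of $\Psi_N$ was not known.

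From the Gaussian theory \cite{BDZ,DRZ,BL} we take barriers, entropic repulsion, truncated second moments, and the decomposition according to the worst irregular scale. The definition of $Z$ follows the derivative martingale of \cite{DRSV}. The use of characteristics along the matrix flow follows \cite{HL,BCH}. Microscopic parametric correlations of Ginibre matrices have been studied with replicas in \cite{FL,Fyo}.

\section{Main results}\label{s:main}

\subsection{Limit law of the space-time maximum.}
\begin{assumption}\label{ass}
The entries of $\sqrt NX_0$ are independent copies of a fixed variable $\chi$ with all moments finite, $\E\chi=\E\chi^2=0$ and $\E|\chi|^2=1$. We put $\kappa_4=\E|\chi|^4-2$.
\end{assumption}

It is convenient to remove the drift. The process $Y_t=\sqrt t\,X_{\log t}$, $t\ge1$, is a matrix Brownian motion of speed $1/N$ started at $X_0$. For $x=(z,t)$ in $\cU=\{t>1,\ |z|^2<t\}$ let
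\[
\mu(x)=\log t+\frac{|z|^2}t-1,\qquad \rho=\rho(x)=\frac{\sqrt{t-|z|^2}}t,\qquad L(x)=\log|\det(Y_t-z)|^2-N\mu(x).
\]
Then $L(x)=2\Psi_N(z/\sqrt t,\log t)$, and $\rho^2t^{-1}\rd x$ corresponds to $(1-|z|^2)\rd z\,\rd t$ in the original variables. For $1\le u<t\wedge t'$, write $s=t-u$, $s'=t'-u$ and
\begin{equation}\label{C}
C_u(x,x')=-\log\Big(u\Big|\frac zt-\frac{z'}{t'}\Big|^2+\frac{u\rho^2s'}{t'}+\frac{u\rho'^2s}t+\frac{ss'}{tt'}\Big).
\end{equation}
At $u=t\wedge t'$ this is the kernel $K$. On compact subsets of $\cU$,
\begin{equation}\label{Cb}
e^{-C_u(x,x')}\asymp|z-z'|^2+s+s',\qquad|\partial_uC_u|\lesssim e^{C_u},\qquad\partial_uC_u(x,x)\asymp1/s .
\end{equation}
Let $(M^x_u)_{x\in\cU,\,1\le u<t}$ be the Gaussian family of continuous martingales with
\[
\E M_u^x=-\tfrac12\kappa_4\rho^4,\qquad{\rm Cov}(M_u^x,M_{u'}^{x'})=C_{u\wedge u'}(x,x')+\kappa_4\rho^2\rho'^2 .
\]
It arises as a limit in Section \ref{s:mart}, and represents the part of the field at $x$ that is known at time $u$. With $k(u)=C_u(x,x)$, the truncated derivative martingale is
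\[
Z_u^{A,x}=(A+2k(u)-M^x_u)\,e^{2M^x_u-2k(u)}\,\one\{M^x_{u'}\le A+2k(u')\text{ for all }u'\le u\}.
\]
Let $[t]_l$ be the last point of $2^{-l}\mathbb Z$ strictly before $t$. The critical chaos is
\begin{equation}\label{Z}
Z^A(\cK)=\lim_{l\to\infty}\int_\cK Z^{A,x}_{[t]_l}\,\frac{\rho^2}t\,\rd x,\qquad Z(\cK)=\lim_{A\to\infty}Z^A(\cK).
\end{equation}
The first limit is weak in ${\rm L}^1$ given $M_1$, and the second is monotone. Finally set
\[
n=\log N,\qquad\fm=2n-\tfrac34\log n .
\]

\begin{theorem}\label{main}
There is an absolute constant $c_*\in(0,\infty)$ with the following property. Let Assumption \ref{ass} hold, and let $\cK_1,\dots,\cK_q\subset\cU$ be compact sets with null boundaries and nonempty disjoint interiors. Then the limits \eqref{Z} exist, $0<Z(\cK_l)<\infty$ almost surely, and for all real $y_1,\dots,y_q$
\[
\lim_{N\to\infty}\P\Big(\max_{\cK_l}L\le\fm+y_l\text{ for all }l\Big)=\E\exp\Big(-c_*\sum_le^{-2y_l}Z(\cK_l)\Big).
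\]
\end{theorem}

By stationarity this contains the theorem of the introduction.

\begin{remark}[Location of the maximum]
In the limit, the maxima over the $\cK_l$ are conditionally independent Gumbel variables. So the overall maximum lies in $\cK_1$ with limiting probability $\E[Z(\cK_1)/\sum_lZ(\cK_l)]$. The law of $\chi$ enters only through $\kappa_4$.
\end{remark}

\begin{remark}[Scope]
We do not treat real entries or the spectral edge. Out of equilibrium, the regions stay away from the initial time. The constant $c_*$ is not explicit.
\end{remark}

\subsection{Proof ideas.}
We use time itself as the branching variable. The ancestor of $x$ at time $u$ is $\frac12\log\E[e^{2L(x)}|\cF_u]$. Since $e^{2L}$ is a polynomial, this is an explicit function of the singular values of $Y_u-z$. Under the measure tilted by $e^{2L(x)}$ it is close to a Brownian motion with drift, in the variable $-\log(t-u)$.

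The main difficulty is that local laws lose a factor $N^\e$, while the limit law is sensitive to factors of order one at every scale. For singular values we remove the loss by a direct martingale argument. The spatial dependence, however, involves singular vectors. We show by an entropy estimate that their law is almost invariant under rotations of the bottom $N^c$ directions. As a result, near a given point, the shift $\zeta\cdot{\rm Id}$ can be replaced by $\zeta$ times an independent Gaussian matrix. A displacement in space then acts as additional time, and all microscopic estimates reduce to singular values. The hard edge relaxation of \cite{BCH}, applied to a system whose size does not depend on $N$, yields the constant $c_*$.

Finally, the Poisson structure of the extremes is obtained by identifying their compensator in time. This requires only one-point and two-point estimates.

\subsection{Outline.}
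Section \ref{s:proof} reduces Theorem \ref{main} to three propositions. Section \ref{s:mart} studies the ancestral martingales and Section \ref{s:micro} the microscopic structure. The three propositions are proved in Section \ref{s:ballot}. The appendix bounds a chain of four resolvents.

\subsection{Notations.}
An event has very high probability if its complement has probability $\OO(N^{-p})$ for every $p$. We write $a\prec b$ if $|a|\le N^\e b$ with very high probability for every $\e>0$. Singular values are in increasing order. The norm $\|\cdot\|_p$ is the Schatten norm for matrices and the ${\rm L}^p$ norm for scalar variables. A standard Gaussian matrix has independent complex Gaussian entries of variance one. The filtration of $Y$ is $(\cF_u)$.

\section{Extremal process: Proof of Theorem \ref{main}}\label{s:proof}

We treat one set $\cK$, and fix a compact neighborhood $\cK'\subset\cU$ of it. All points below are in $\cK'$.

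\subsection{The ancestral path.}
Let $u_k=u_k^x$ solve $C_{u_k}(x,x)=k$, so that $t-u_k=e^{-k}(1+\OO(e^{-k}))/(2\rho^2)$. We call $k$ the scale. It starts at $C_1(x,x)=\OO(1)$, and we write $\cF^k=\cF_{u_k}$. Define
\[
H_u^x=\tfrac12\log\E\big[e^{2L(x)}\,\big|\,\cF_u\big],\qquad V^x_k=H^x_{u_k}-n-(1-\lambda)k,\qquad\lambda=\frac{3\log n}{4n}.
\]
Note that $V_n=H_{u_n}-\fm$. We show in Section \ref{s:brackets} that, with $c_0=\frac12\log2\pi$,
\begin{equation}\label{conv}
H^x_u-n+C_u(x,x)\ \longrightarrow\ M^x_u+c_0
\end{equation}
in law. The convergence is uniform in $x$ for $u=1$, and locally uniform in $u<t$ for finitely many $x$.

By Skorokhod's representation we may and do condition on $Y_1$. Thus $Y_1$ is a deterministic sequence along which \eqref{conv} holds uniformly at $u=1$, and along which the estimates of Section \ref{s:inputs} keep very high probability. In particular $H_1^x=n+\OO(1)$.

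Around $x$ we use microscopic coordinates
\begin{equation}\label{micro}
x'=\big(z+\zeta\sqrt{t/N},\ t+\tau/(N\rho^2)\big).
\end{equation}
Let ${\rm cell}(x)=\{|\zeta|\le1,\,-2\le\tau\le-1\}$ and ${\rm box}_r(x)=\{|\zeta|^2\le r,\,|\tau|\le r\}$, with $r\ge10$. For $y<A$ put
\begin{gather*}
\cE=\{x:\ L>\fm+y\text{ somewhere in }{\rm cell}(x)\cap\cK\},\qquad g_r(x)=\frac{\one_\cE(x)}{|\cE\cap{\rm box}_r(x)|},\\
\cB(x)=\{V^x_k\le A\text{ for all }k\le n,\ \ V_n^x\ge2y-A\}.
\end{gather*}
One exceedance produces a set of volume $\asymp N^{-2}$ in $\cE$, so $g_r\lesssim N^2$.

\subsection{Three estimates.}
\begin{proposition}[Barrier]\label{p:barrier}
For every $\e>0$ there are events $\cG$ with $\liminf\P(\cG)\ge1-\e$ such that
\[
\lim_{A\to\infty}\limsup_N\sup_xN^2\,\P(\cG,\,x\in\cE,\,\cB(x)^c)=0\ \text{ for each }y,\qquad\lim_{y\to\infty}\limsup_N\sup_xN^2\,\P(\cG,\,x\in\cE)=0 .
\]
\end{proposition}

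\begin{proposition}[Intensity]\label{p:intensity}
We have $\P(\cB(x))\lesssim N^{-2}$. There are absolute constants $c_r(b)$, nonincreasing in $r$ and nondecreasing in $b$, such that for fixed $x$ in the interior of $\cK$ and a fixed scale $k$,
\[
\E\big[g_r(x)\one_{\cB(x)}\,\big|\,\cF^k\big]-e^{-2y}c_r(A-y)\,\frac{\rho^2}t\,(A-V_k)\,e^{2H_{u_k}-2n}\,\one\{\max_{i\le k}V_i\le A\}\longrightarrow0\quad\text{in }{\rm L}^1 .
\]
\end{proposition}

\begin{proposition}[Separation]\label{p:sep}
For every $\e>0$ there are events $\cB'(x)\subset\cB(x)$ such that, for large $N$,
\[
N^2\,\P(\cB(x)\setminus\cB'(x))\le\e,\qquad N^4\iint\P(\cB'(x)\cap\cB'(x'))\,\rd x\,\rd x'\le C_\e .
\]
The part of the integral with $|t-t'|\le1/r$ and $x'\notin{\rm box}_r(x)$ tends to $0$ as $N\to\infty$ and then $r\to\infty$. Moreover, for some $y$ and $A$ we have $\P(\cB(x),\,L(x)>\fm+y)\gtrsim N^{-2}$.
\end{proposition}

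\subsection{Proof of Theorem \ref{main}.}
\emph{Step 1: one point per cluster.} Let $c(b)=\inf_rc_r(b)$. Let $r=r_N\to\infty$ so slowly that Proposition \ref{p:intensity}, integrated over $x$, holds with $c$ at all dyadic conditioning times.

Take an independent Poisson process of points $x$ with labels in $(0,\infty)$, of Lebesgue intensity. Select $x\in\cE$ if it has the smallest label in $\cE\cap{\rm box}_r(x)$. Given $Y$, the selected points have intensity $g_r$ and pair intensity $\OO(N^4)$, and none lies in the box ${\rm box}_{r/2}$ of another. There is a selected point exactly when $\max_\cK L>\fm+y$. Let $\cN_N$ record the times of the selected points that satisfy $\cB(x)$. Proposition \ref{p:barrier} gives
\begin{equation}\label{void}
\lim_{A\to\infty}\limsup_N\big|\P(\max\nolimits_\cK L\le\fm+y)-\P(\cN_N=0)\big|=0 .
\end{equation}
Apply the second moment method to the volume of $\{x\in\cK:\cB'(x),\,L(x)>\fm+y\}$. By Proposition \ref{p:sep}, $\liminf\P(\max_\cK L>\fm+y)>0$ for some $y$. With \eqref{void}, this shows that $c(b)>0$ for large $b$.

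\emph{Step 2: the compensator.} By Proposition \ref{p:sep}, after removing $\OO(\e)$ points on average, $\cN_N$ has a bounded second moment and asymptotically no two points at the same time. So its mass is uniformly integrable, and in any subsequential limit $(M,\cN)$ the process $\cN$ is simple. The proof of \eqref{conv} applies conditionally on any $\cF_u$. Hence the increments of $M$ after $u$ are independent of the past of $(M,\cN)$.

Put $A'=A-c_0$ and $\theta=e^{2c_0-2y}c(A-y)$. Integrals over $x$ pass to the limit along \eqref{conv}, because the integrands are bounded when $t-u$ is bounded below, and bounded in ${\rm L}^1$ otherwise. Proposition \ref{p:intensity} therefore gives, for dyadic $u<u'$,
\[
\E\big[\cN(u,u']\ \big|\ (M,\cN)\text{ up to time }u\big]=\theta\int_{\cK\cap\{u<t\le u'\}}Z_u^{A',x}\,\frac{\rho^2}t\,\rd x .
\]
Sums of such conditional expectations over dyadic partitions converge weakly in ${\rm L}^1$ to the compensator of $\cN$ \cite{Rao}. Taking $y$ with $\theta>0$, we see that $Z^{A'}(u)=Z^{A'}(\cK\cap\{t\le u\})$ exists. It is a function of $M$ that does not depend on $y$, and the compensator is $\theta Z^{A'}(u)$. The compensator of a simple point process has jumps at most one. Since $\theta\to\infty$ as $y\to-\infty$, the process $Z^{A'}$ is continuous.

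\emph{Step 3: the void probability.} The process $\one\{\cN[1,u]=0\}\exp(\theta Z^{A'}(u))$, stopped when $Z^{A'}$ reaches a level $b$, is a bounded martingale of finite variation. It is orthogonal to the continuous martingales associated with the variables $\exp(\ii\sum_l\xi_lM^{x_l}_{u_l})$, which span a dense subspace of ${\rm L}^2(M)$. So its terminal value has conditional mean one given $M$. Letting $b\to\infty$,
\[
\P(\cN=0\,|\,M)=\exp\big(-\theta Z^{A'}(\cK)\big).
\]
Now let $A\to\infty$ in \eqref{void}. This gives the limit in the theorem, with $c_*=e^{2c_0}\sup_bc(b)>0$. By the last part of Proposition \ref{p:barrier}, that limit tends to one as $y\to\infty$, so $c_*Z(\cK)<\infty$ almost surely. Since $\E Z^A(\cK)>0$ for large $A$, both $c_*$ and $Z(\cK)$ are finite. For several sets we superpose the corresponding processes. Their compensators add, and the argument is unchanged.

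\emph{Step 4: positivity.} Finite linear combinations $\phi$ of the covariance functions of $M-M_1$ are dense in its Cameron--Martin space, and each is bounded on $\cK$, say by $b$. The approximations in \eqref{Z} satisfy $Z^A(M+\phi)\le e^{2b}Z^{A+b}(M)$. This passes to the limit, since convex combinations of the approximations converge almost surely (Mazur's lemma) and the laws of $M$ and $M+\phi$ are equivalent. So $\{Z(\cK)=0\}$ is invariant under these shifts. By the Gaussian zero-one law \cite[Section 2.5]{Bog} it has probability zero. \qed

\section{The ancestral martingales}\label{s:mart}

\subsection{Moments of determinants.}
Let $T$ be a square matrix with singular values $\sigma_i$, and $G$ a standard Gaussian matrix. Put
\[
I_v(T)=\E|\det(T+\sqrt vG)|^2,\qquad h_v(T)=\tfrac12\log\E|\det(T+\sqrt vG)|^4,\qquad m_T(w)=\sum_i\frac w{\sigma_i^2-w^2}.
\]
Then $H^x_u=h_{s/N}(Y_u-z)-N\mu(x)$. We use the standard duality for integer moments (see \cite{Gre}):
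\begin{equation}\label{dual}
\E|\det(T+\sqrt vG)|^{2p}=c_p\int_{\mathbb R_+^p}\prod_{i<j}(q_i-q_j)^2\prod_je^{-q_j}\det(TT^*+vq_j)\,\rd q,
\end{equation}
where $c_p$ makes the right side equal to one when the determinants are omitted. For $p=2$ it says that $e^{2h_v}=I_v^2\,{\rm Var}(q)$, where $q$ has the log-concave density proportional to $e^{-q}\det(TT^*+vq)$.

We call $T$ \emph{$S$-regular} if $|m_T(w)-\ii|\le S^{-1/2}$ for $|w-\ii S|\le S/2$.

\begin{lemma}\label{l:h}
Let $\psi_i=\partial h_v/\partial(\sigma_i^2)$.

(i) We have $0\le\psi_i\le\sigma_i^{-2}$ and $\sum\psi_i\le1/v$, and likewise for $\log I_v$. Both functions are $2v^{-1/2}$-Lipschitz for $\|\cdot\|_2$.

(ii) Let $S$ be large and $T$ be $S$-regular, possibly up to a constant factor in the error. For $|v-S|\le S/4$,
\[
\psi_i=\frac{1+\OO(S^{-1/2})}{\sigma_i^2+v^2},\qquad\partial_vh_v,\ \partial_v\log I_v=1+\OO(S^{-1/2}),\qquad\E|\det(T+\sqrt vG)|^{2p}\le S^{C_p}I_v^p .
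\]
\end{lemma}

\begin{proof}
Under the probability measure defined by \eqref{dual} with $p=2$, we have $\psi_i=\E(\sigma_i^2+vq_1)^{-1}$. The integral of $\partial_{q_1}+\partial_{q_2}$ applied to the integrand is a nonpositive boundary term. This gives $v\sum\psi_i\le1$, and (i) follows.

For (ii), the logarithmic derivative of $e^{-q}\det(TT^*+vq)$ is $(v/q)^{1/2}\im m_T(\ii\sqrt{vq})-1$. It vanishes at $q=v+\OO(\sqrt S)$, and by Cauchy's estimate its derivative is $\asymp-1/S$ for $|q-v|\le S/10$. By log-concavity, each $q_j$ equals $v+\OO(\sqrt S)$ with exponential tails. This remains true if one factor $\sigma_i^2+vq_1$ is deleted, which gives the estimate for $\psi_i$. The moment bound follows from \eqref{dual}. Finally $\partial_v\log I_v=(\E q-1)/v$ and $\partial_vh_v=(\E q_1-2)/v$.
\end{proof}

Let $\Q=\Q^x$ be the measure with density $\exp(2H^x_{u_n}-2H^x_1)$. Each $e^{2H^{x'}}$ is a $\P$-martingale. By Lemma \ref{l:h}(i) and Girsanov's theorem, up to time $u_n$,
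\begin{equation}\label{drift}
\rd\langle H^x\rangle\le2\,\rd u/s\lesssim\rd k;\qquad\text{under }\Q,\quad H^x-\langle H^x\rangle\ \text{ and }\ H^{x'}-H^x+\langle H^{x'}-H^x\rangle\ \text{ are martingales.}
\end{equation}
Thus, from any starting matrix, the increment of $H^x$ over $j$ scales has exponential moments of every real order bounded by $e^{Cj}$, under $\P$ and $\Q$. In particular, events of very high probability are the same for $\P$ and $\Q$.

\subsection{Resolvent estimates.}\label{s:inputs}
Let $\sG^z_u(w)$ be the resolvent of $\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$ with $T=Y_u-z$, and let $\Lambda^z_\eta=|\sG_u^z(\ii\eta)|$. Note that $\Lambda_\eta\asymp\sum_{l\ge0}\im\sG(\ii2^l\eta)$. Each $Y_u/\sqrt u$ is an i.i.d.\ matrix, so the following known results apply. They hold for $x,x'\in\cK'$ and $\max(N^{-1+\e},s)\lesssim\eta\lesssim1$; thus either $z$ is in the bulk at time $u$, or $\eta\asymp1$.

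\begin{itemize}
\item[(a)] Local law \cite{AEK,CEHS,CEX}. We have $\|Y_u\|\lesssim1$ with very high probability. For $\im w=\eta\ge|\re w|$, we have $\frac1{2N}\Tr\sG(w)-m^z_u(w)\prec1/(N\eta)$. The deterministic function $m_u^z$ is constant along the characteristics $\dot w=-m_u^z(w)$. It satisfies $m_u^z(\ii\rho s)=\ii\rho$ and $m_u^z(w)=\ii\rho+\OO(|w|+s)$.
\item[(b)] Two resolvents (\cite[(3.26)]{CEX}, with the main term computed in \cite[Section 5.2.2]{BCH}). If $R^x=T^*(TT^*+\rho^2s^2)^{-1}$ and $s,s'\ge N^{-1+\e}$, then
$\frac2N\re\Tr R^x(R^{x'})^*-\partial_uC_u(x,x')\prec N^{-1}(s\wedge s')^{-2}$.
\item[(c)] Decay of overlaps \cite{CEX}. We have $N^{-1}\Tr\im\sG^z(\ii\eta)\im\sG^{z'}(\ii\eta')\prec|z-z'|^{-2}$, and hence the same bound for $N^{-1}\Tr\Lambda^z_\eta\Lambda^{z'}_{\eta'}$.
\item[(d)] Thermalization \cite[Theorem 2.2]{CEHS}. For $z$ in the bulk and $i,j\le cN$, the scalar product of the $i$-th left and the $j$-th right singular vector of $T$ is $\prec N^{-1/2}+\delta_{ij}i/N$.
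\item[(e)] Global fluctuations \cite[Proposition 3.3]{CES}. For $\eta\asymp1$, the joint moments of $\log\det(TT^*+\eta^2)$, centered by its deterministic term of order $N$, converge at a polynomial rate to Gaussian moments. For $u=1$ and $\eta=\rho s$ the limit is $M_1^x$.
\end{itemize}
Estimates on resolvents hold simultaneously in all parameters, by a grid argument. Integrating (a) in $\eta$ and using \eqref{dual}, we get
\begin{equation}\label{logI}
\log I_{s/N}(Y_u-z)-N\mu(x)\prec1\qquad(s\ge N^{-1+\e}).
\end{equation}

\subsection{Brackets.}\label{s:brackets}
\begin{lemma}\label{l:br}
Fix $\e>0$. The following hold outside an event whose complement has very high probability.

(i) On $\{u:s,s'\ge N^{-1+\e}\}$, the total variation of $\langle H^x,H^{x'}\rangle_u-C_u(x,x')$ is at most $N^{-\e/3}$.

(ii) If $d(x,x')^2\asymp e^{-k}\ge N^{-1+\e}$ and $u_n^x\le u_n^{x'}$, then $\langle H^x,H^{x'}\rangle$ has total variation $\OO(1)$ on $[u_k^x,u_n^x]$.

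(iii) If $d(x,x')^2\lesssim t'-u\asymp e^{-k}\ge N^{-1+\e}$, then under $\Q^x$ the variable $H^{x'}_u-H^x_{u_k}$ has Gaussian tails, with constants of order one.
\end{lemma}

\begin{proof}
By (a), the proof of Lemma \ref{l:h}(ii) shows that the variable $qs/N$ concentrates at $\rho^2s^2$. Hence $\psi_i=(1+\OO_\prec((Ns)^{-1/2}))/(\sigma_i^2+\rho^2s^2)$. The holomorphic gradient of $H^x$ is $R^x$ with its singular values replaced by $\sigma_i\psi_i$. So (i) follows from (b) and the Cauchy--Schwarz inequality.

For (ii), take $\e'=\e/10$. Times with $s\ge N^{-1+\e'}$ are covered by (i) and \eqref{Cb}. At later times, Lemma \ref{l:h}(i) gives $\sigma_i\psi_i\lesssim(\sigma_i+1/N)^{-1}$ for both points. So both gradients are dominated by $N^{\e'}\Lambda_{N^{-1+\e'}}$. If $|z-z'|^2\gtrsim e^{-k}$, the rate of the bracket is $\prec N^{2\e'}e^k$ by (c). If $t'-t\gtrsim e^{-k}$, the same bound holds because the second gradient has operator norm $\lesssim e^k$ and $\Tr\Lambda\prec N$. These times therefore contribute $\oo(1)$.

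For (iii), the bracket of $H^{x'}-H^x$ at time $u\wedge u_k$ is $\OO(1)$ by (i) and \eqref{Cb}. Between $u$ and $u_k$, the remaining process has bounded bracket and drift by \eqref{drift}.
\end{proof}

We can now prove \eqref{conv}. Laplace's method in \eqref{dual} gives, for $s\asymp1$,
\[
h_{s/N}(T)=\log\det(TT^*+\rho^2s^2)-N\rho^2s+\log{\rm Var}(q)+c_0+\oo(1).
\]
Here ${\rm Var}(q)^{-1}\sim(s/N)^2\Tr(TT^*+\rho^2s^2)^{-2}$. By (a) and (b) with $x=x'$, this is asymptotic to $e^{C_u(x,x)}/N$. So (e) gives \eqref{conv} at $u=1$. The centered field in (e) has Lipschitz constant $\prec1$, by interpolation between (a) and the bound $\OO(N)$ on its higher derivatives. Kolmogorov's criterion down to a polynomial scale then gives uniformity. For $u>1$, apply Lemma \ref{l:br}(i) and the martingale central limit theorem.

\subsection{A local law without loss.}
In microscopic units, $T=N\rho(Y_u-z)$ is a Brownian motion of speed one, and the time remaining until $t$ is $S=N\rho^2(t-u)$. At scale $n-j$ we have $S\sim e^j/2$.

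\begin{lemma}\label{l:ll}
Fix $\e>0$, and suppose $T$ is $S$-regular when the remaining time is $S$. Under $\P$ or $\Q$, with conditional probability at least $1-C\exp(-S^c)$, at every remaining time $S'\le S$ we have
\[
|m_T(w)-\ii|\le\varphi:=2S^{-1/2}+S^{\e/2}/\eta\qquad\text{for }|w-\ii S'|\le S/2,\quad\eta=\im w\ge S^\e .
\]
\end{lemma}

\begin{proof}
Let $w$ move down at unit speed, which preserves the domain. By It\^o's formula, $m_T(w)$ has drift $(m_T-\ii)m_T'$. Its martingale part has bracket at rate $\lesssim\im m_T/\eta^3$. Stop when the estimate first fails. Until then $|m_T''|\lesssim\eta^{-2}$, so $|m_T'|\lesssim\sqrt\varphi/\eta$ by interpolation. The drift integrates to $\OO(\int\varphi^{3/2}\rd\eta/\eta)=\oo(\varphi)$. The bracket is $\OO(\eta^{-2})$, so the martingale exceeds $S^{\e/2}/(4\eta)$ with probability $\OO(e^{-cS^\e})$. A union bound over a grid of $S^C$ starting points proves the claim under $\P$. It transfers to $\Q$ because the conditional density has second moment at most $S^C$.
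\end{proof}

Fix a small $\delta>0$, to be chosen in Proposition \ref{p:pencil}. Let $j_*$ be the largest power of two below $\delta n$. A \emph{level} is a power of two not exceeding $j_*$. Let $\beta_k-\lambda k$ be the $\Q$-Brownian motion obtained by normalizing the martingale part of $V$ to have bracket $\rd k$, with $\beta=V$ initially.

For a level $j$, let $\cR_j\in\cF^{n-j}$ be the event that for each level $i\ge j$, the matrix $T$ at scale $n-i$ is regular for its remaining time and $\sup_{k\le n-i}|V_k-\beta_k|\le e^{-i/8}$. By (a) and Lemma \ref{l:br}(i), $\cR_{j_*}$ has very high probability. On the event of Lemma \ref{l:ll}, Lemma \ref{l:h}(ii) gives $\rd\langle H\rangle=(1+\OO(S'^{-1/2}))\rd k$ for $S'\ge S^{2\e}$. Hence
\begin{equation}\label{R}
\Q(\cR_j^c\,|\,\cF^{n-2j})\le C\exp(-e^{cj})\qquad\text{on }\cR_{2j}.
\end{equation}

\begin{lemma}\label{l:time}
Let $i\in[8j,16j]$ be a level. Let $x'=(z,t')$ and $u$ satisfy $|t'-t|\lesssim t'-u\asymp e^j/N$. On $\cR_i$, under $\Q(\cdot\,|\,\cF^{n-i})$, the variable $H^{x'}_u-H^x_{u_{n-j}}$ has Gaussian tails with constants of order one, outside an event of probability $C\exp(-e^{cj})$.
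\end{lemma}

\begin{proof}
We have $\partial_t\mu=\rho^2$. So at scale $n-i$ the estimate on $\partial_vh_v$ gives $H^{x'}-H^x=\OO(e^{j-i/2})+\oo(1)$. On the event of Lemma \ref{l:ll}, at a remaining time $S'\ge Ce^j$, the coefficients $\psi$ of the two points agree up to a relative error $\OO(e^j/S'+S'^{-1/2})$. So the difference has bounded bracket up to remaining time $Ce^j$. Conclude with \eqref{drift}.
\end{proof}

\section{Microscopic structure}\label{s:micro}

We work in the units \eqref{micro}. Given a diagonal matrix $\Sigma$ of singular values at remaining time $S$, the \emph{Gaussian pencil} is
\[
\wt D(\zeta,\tau)=\det(\Sigma+B_\tau-\zeta G),\qquad\tau\ge-S .
\]
Here $B$ is a Brownian motion with $B_{-S}=0$, and $G$ is an independent standard Gaussian matrix. The \emph{window} is the set $\{|\zeta|^2,|\tau|\le S^{1/4}\}$. If $\Sigma$ is $S$-regular, Lemma \ref{l:h} gives $\fs\lesssim\|\wt D\|_p\le S^{C_p}\fs$ in twice the window, for $p\ge2$ and $\fs=I_S(\Sigma)^{1/2}e^{(|\zeta|^2+\tau)/2}$.

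\subsection{Stability of determinants.}
Write $E_\ell$ for the upper left $\ell\times\ell$ corner of $E$, and $\Pi_\ell=\prod_{i>\ell}\sigma_i$.

\begin{lemma}\label{l:det}
Let $v$ be large, $v^3\le\ell\le\sqrt K$, and $\im m_\Sigma(\ii\eta)\le2$ for $v\le\eta\le\ell$.

(i) Let $E$ be a $K\times K$ matrix. Suppose it is Gaussian with variance $v$, or that its law is bi-unitarily invariant and $\|E\|_2^2\le K^2v$. Then
$\E|\Pi_K\det(\Sigma_K+E)-\Pi_\ell\det(\Sigma_\ell+E_\ell)|^2\lesssim v^2\ell^{-1}I_v(\Sigma)$.

(ii) If $E$ is Gaussian with variance $v$, and $\Delta$ is any random matrix with $\|\Delta\|\le\e\le1/\ell$, then
$\Pi_\ell^2\,\E|\det(\Sigma_\ell+E_\ell+\Delta)-\det(\Sigma_\ell+E_\ell)|^2\lesssim\e I_v(\Sigma)$.
\end{lemma}

\begin{proof}
The hypothesis gives $\sigma_\ell\gtrsim\ell$ and $\sum_{i>\ell}\sigma_i^{-2}\lesssim1/\ell$. As in Lemma \ref{l:h}, it also gives $\E q\lesssim v$ and $\partial_{v'}\log I_{v'}\lesssim1$ for $v\le v'\le6v$.

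(i) Expand in principal minors. The difference is $\sum_{J\not\subset[1,\ell]}\det E_{JJ}\prod_{i\notin J}\sigma_i$, and its terms are orthogonal by invariance under phases. Let $j=|J|$. In the Gaussian case $\E|\det E_{JJ}|^2=j!v^j$, so the total is at most
\[
\int_0^\infty e^{-q}\det(\Sigma^2+qv)\,qv\sum_{i>\ell}\sigma_i^{-2}\,\rd q\lesssim v^2\ell^{-1}I_v .
\]
In the invariant case, the Cauchy--Binet formula and Maclaurin's inequality give $\E|\det E_{JJ}|^2\le(Kv)^j/\binom Kj$. This is $\lesssim j!v^j$ for $j\le\sqrt K$, and at most $j!(ev)^j$ for all $j$. The terms with $j>\sqrt K$ contribute at most $2^{-\sqrt K}I_{2ev}\le2^{-\sqrt K}e^{Cv}I_v$.

(ii) Let $s_i$ be the singular values of $T=\Sigma_\ell+E_\ell$. The difference is at most $\prod(s_i+\e)-\prod s_i\le\sqrt\e\prod(s_i+\sqrt\e)$, by convexity. Its square is $\lesssim\e\det(TT^*+\ell\e)\lesssim\e I_{\ell\e}(T)$. Now average over $E$.
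\end{proof}

To a field $D$ we associate $L=\log|D|^2-|\zeta|^2-\tau+{\rm const}$ and $H=\frac12\log\E[e^{2L}|\text{past}]$. For the pencil they are denoted by $\wt L,\wt H$, and the past includes $G$.

\begin{lemma}\label{l:up}
Let $\Sigma$ be $S$-regular. Let $D$ be holomorphic in $\zeta$, and a continuous martingale in $\tau$ for the same filtration as $\wt D$. Suppose that $\|D\|_8\le S^C\fs$ and $\|D-\wt D\|_2\le S^{-\gamma}\fs$ in twice the window, with $\gamma$ large. Then $\sup|D-\wt D|/\fs$ over the window has ${\rm L}^4$ norm at most $S^{-c\gamma}$. For each $x'$ in the window, outside an event of probability $S^{-c\gamma}$ for $\P$ and for the tilted measures,
\[
\sup_{u\le u_n^{x'}}|H_u^{x'}-\wt H_u^{x'}|\le S^{-c\gamma},\qquad\sup_{\rm window}|e^{L/2}-e^{\wt L/2}|\le S^{-c\gamma}\exp(H^x_{u_n}/2).
\]
The constant $c>0$ does not depend on $\gamma$.
\end{lemma}

\begin{proof}
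H\"older's inequality gives $\|D-\wt D\|_4\le S^{C-\gamma/3}\fs$. Apply the mean value inequality and Doob's inequality on each of the $\OO(S)$ unit cells. Next, $|e^{H/2}-e^{\wt H/2}|$ is at most the conditional ${\rm L}^4$ norm of $e^{L/2}-e^{\wt L/2}$, to which Doob's inequality applies. By Lemma \ref{l:h}, after normalization by the initial value of $H^x$, the variable $\sup_u\exp(-\wt H^{x'}_u)$ and the tilting density have moments at most $S^C$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Replacing the shift by a Gaussian matrix.}
Let $u_*=u_{n-j_*}$, and let $S$ be the corresponding remaining time, so that $N^{\delta/3}\le S\le N^\delta$. Write $N\rho(Y_{u_*}-z)=U_1\Sigma U_2^*$. Let $B$ be the increment of $N\rho\,U_1^*YU_2$ after $u_*$, and put
\[
W=\rho\sqrt{Nt}\,U_1^*U_2,\qquad D(\zeta,\tau)=e^{-\sqrt{N/t}\,\bar z\zeta}\det(\Sigma+B_\tau-\zeta W).
\]
By a Taylor expansion of $\mu$, the fields $L,H$ associated with $D$ are the true ones in the window, up to $\OO(N^{-1/4})$. Let $\cS=\sigma(\cF^{3n/4},\Sigma,B)$. The density of $\Q$ is $\cS$-measurable.

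\begin{proposition}\label{p:pencil}
Fix $\gamma$ large, and then $\delta$ small. On an extension of the probability space there are a matrix $G$ and an event $\cO$, both determined at time $u_*$, with the following properties. The matrix $G$ is standard Gaussian and independent of $\cS$. We have $\Q(\cO^c)\le S^{-\gamma}$. Conditionally on $\cF^{3n/4}$ and $\Sigma$, the two norm bounds of Lemma \ref{l:up} hold when restricted to $\cO$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:br}(iii) and a grid argument, $H^{x'}_{u_*}\le H^x_{u_*}+\log S$ in twice the window with very high probability. Lemma \ref{l:h}(ii) at $z'$ then gives
\begin{equation}\label{eight}
\E[|D|^8\,|\,\cF_{u_*}]\le S^C\fs^8\qquad\text{with very high probability.}
\end{equation}
For the ${\rm L}^2$ bound, take integers $S_1\approx S^{100\gamma}$, $\ell=S_1^{100}$ and $K=\ell^{100}$. Choose $\delta$ so that $K\le N^{1/100}$.

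\emph{Step 1: approximate invariance.} Work under $\Q$, given $\cF^{3n/4}$. Let $T_0$ be the microscopic matrix at that scale, and $v\asymp N^{1/4}$ the microscopic time elapsed until $u_*$. Given $\Sigma$, the pair $(U_1,U_2)$ has density
\[
\exp\big(2v^{-1}\re\Tr U_1\Sigma U_2^*T_0^*-f(\Sigma)\big)
\]
with respect to Haar measure. The normalization $f$ is convex, symmetric, and even in each $\sigma_i$. Therefore $0\le\partial_1f\le\partial_2f\le\cdots$. The density of $\Sigma$ is proportional to
\[
\prod_i\sigma_i\prod_{i<j}(\sigma_i^2-\sigma_j^2)^2\exp\big(-v^{-1}\Tr\Sigma^2+2h_S(\Sigma)+f(\Sigma)\big).
\]
Integrate by parts against the vector field $b_i=\sigma_i\eta^4/(\sigma_i^2+\eta^2)^2$, with $\eta=\sqrt v$. The terms $\partial_ih_S\ge0$ have a favorable sign, and we obtain
\[
\E_\Q\sum_ib_i\partial_if\le\E_\Q\Big[\frac2v\sum_i\sigma_ib_i+\eta^3\partial_\eta\big(\im m_\Sigma(\ii\eta)\big)^2\Big].
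\]
By (a) and Cauchy's estimate, the expression in brackets is $\prec\eta^3/v+\eta\asymp\eta$. Also $\sum_{i>K}b_i\gtrsim\eta^2$ and $\sigma_K\asymp K$ with very high probability. By monotonicity of $\partial_if$ in $i$, on that event $\sum_{i\le K}\sigma_i\partial_if$ has mean at most $N^\e K^2/\eta$.

Let $\Sigma^0$ be $\Sigma$ with its first $K$ entries set to zero. The relative entropy of the law of $(U_1,U_2)$ with respect to the law defined by $\Sigma^0$ is
\[
\sum_{i\le K}\sigma_i\partial_if-f(\Sigma)+f(\Sigma^0)\le\sum_{i\le K}\sigma_i\partial_if .
\]
By Pinsker's inequality we may use the latter law, at a cost $N^{-1/20}$ in $\Q$-probability. The law of $W$ is then invariant under independent left and right rotations of the first $K$ coordinates. We condition on the orbit of $W$ under these rotations.

\emph{Step 2: Schur complement.} Split matrices into blocks $(11),(12),(21),(22)$ of sizes $K$ and $N-K$. Let $\widehat E=(\Sigma\vee\sigma_K)^{-1/2}E(\Sigma\vee\sigma_K)^{-1/2}$. Lemma \ref{l:chain} with $\eta=K/N$ gives
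\[
\|\widehat W\|_2\prec1,\qquad\|\widehat W\|_4\prec K^{-1/4},\qquad\text{and so}\quad\vartheta:=\|W_{11}\|_2^2/K^2\prec1 .
\]
These quantities depend only on the orbit. A standard Gaussian matrix satisfies the same bounds, since $\sigma_i\gtrsim i$ for $i\ge K$.

Let $E=B_\tau-\zeta W$, with $|\zeta|^2\le S_1$ and $S/2\le\tau+S\le S_1$. Then
\[
\det(\Sigma+E)=\Pi_K\det(1+\widehat E_{22})\det(\Sigma_K+E_{11}-\Xi),\qquad\Xi=E_{12}(\Sigma_{22}+E_{22})^{-1}E_{21},
\]
and $\|\Xi\|_2\lesssim K\|\widehat E\|_4^2\prec S_1\sqrt K$. Expand $\log\det(1+\widehat E_{22})$. The terms of order at least three are $\lesssim\|\widehat E\|_2^2\|\widehat E\|_4\prec S_1^2K^{-1/4}$. The terms of order one and two that contain $B$ are centered Gaussian polynomials with variance $\prec S_1^2/K$. Hence
\[
e^{-\sqrt{N/t}\,\bar z\zeta}\det(1+\widehat E_{22})=e^{p(\zeta)}\big(1+\OO_\prec(K^{-1/5})\big).
\]
Here $p$ is a polynomial of degree two with $p(0)=0$, which depends only on $\Sigma$ and the orbit.

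\emph{Step 3: the corner is Gaussian.} Write $W_{11}=P^*W_0Q$ with $P,Q$ independent Haar unitaries. The first $\ell$ columns of $P$ are $\Gamma(\Gamma^*\Gamma)^{-1/2}$, with $\Gamma$ a standard Gaussian $K\times\ell$ matrix. If $Q'$ denotes the first $\ell$ columns of $Q$, then $\Gamma^*W_0Q'=G_\ell(Q'^*W_0^*W_0Q')^{1/2}$. Here $G_\ell$ is standard Gaussian and independent of $\cS$ and of the orbit. Complete it to $G$ with independent entries. Since $\|W_0\|_4^2\prec K^{3/2}$, concentration of quadratic forms gives
\[
\|K^{-1}Q'^*W_0^*W_0Q'-\vartheta\|+\|K^{-1}\Gamma^*\Gamma-1\|\prec\ell K^{-1/2}.
\]
Thus $\|W_\ell-\sqrt\vartheta G_\ell\|\prec\ell K^{-1/4}$. By invariance, also $\|\Xi_\ell\|\prec\ell\|\Xi\|_2/K$.

Put $v=\tau+S+\vartheta|\zeta|^2$ and $\wt D_\vartheta=\det(\Sigma+B_\tau-\zeta\sqrt\vartheta G)$. The matrix $E_{11}-\Xi$ is bi-unitarily invariant, and $\|E_{11}-\Xi\|_2^2\le K^2(v+1)$ with very high probability. Apply Lemma \ref{l:det}(i) to this matrix and to the Gaussian one, and then Lemma \ref{l:det}(ii) to the two corners. This gives, for typical orbits,
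\begin{equation}\label{L2}
\E\big[|e^{-p}D-\wt D_\vartheta|^2;\text{ the bounds above hold}\big]\lesssim\ell^{-1/2}I_v(\Sigma).
\end{equation}
Let $\E_B$ denote the average over $B$ only. By the moment bound in Lemma \ref{l:h}(ii), the exceptional values of $B$ contribute at most a fraction $N^{-100}$ of $\E_B|e^{-p}D|^2+\E_B|\wt D_\vartheta|^2$.

\emph{Step 4: identification of $p$ and $\vartheta$.} Take $\tau+S=S_1$ and the nine points $\zeta=S_1^{1/4}(a+\ii b)$ with $a,b\in\{0,\pm1\}$. Lemma \ref{l:h}(i) and Gaussian concentration give $\E_B|\wt D_\vartheta|^2\asymp I_v(\Sigma)$. By \eqref{L2}, with probability $1-\OO(\ell^{-1/4})$ we also have $\E_B|e^{-p}D|^2\asymp I_v(\Sigma)$. On the other hand, \eqref{logI} gives
\[
\log\E_B|D|^2=\log I_{S_1}(\Sigma)+|\zeta|^2+\OO_\prec(1),\qquad\log I_v(\Sigma)=\log I_{S_1}(\Sigma)+\vartheta|\zeta|^2+\OO_\prec(1).
\]
So $|2\re p(\zeta)+(\vartheta-1)|\zeta|^2|\le N^\e$ at the nine points. It follows that $\vartheta-1$ and the coefficients of $p$ are $\OO(S_1^{-1/5})$.

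Let $\cO$ be the event that the coupling of Step 1 succeeds and that the preceding bounds hold, those involving $B$ being required with conditional probability $1-N^{-1000}$. In the window, with $v_0=\tau+S$,
\[
\E|\wt D_\vartheta-\wt D|^2=I_{v_0+\vartheta|\zeta|^2}-2I_{v_0+\sqrt\vartheta|\zeta|^2}+I_{v_0+|\zeta|^2}\lesssim SS_1^{-1/5}\fs^2 .
\]
Together with \eqref{L2}, this proves the ${\rm L}^2$ bound.
\end{proof}

The path $V$ between the scales $3n/4$ and $n-j_*$ is not $\cS$-measurable, so it may depend on $G$. For those scales, define $\widehat V_k$ by replacing $H^x_{u_k}$ with $H^{x'}_{u_*}$, where $x'=(z,u_*+t-u_k)$. This is a function of $\Sigma$. At the other scales let $\widehat V=V$. Then $\widehat V$ is $\cS$-measurable. Lemma \ref{l:br}(iii) on a polynomially fine grid would lose too much, so we use integer $k$ and extend $\widehat V$ as a step function in this range. With \eqref{drift},
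\begin{equation}\label{hat}
\Q\big(\sup_k|V_k-\widehat V_k|>\log^2n\big)\le n^{-100}.
\end{equation}

\subsection{Universality of the end of the path.}
\begin{proposition}\label{p:univ}
There are $c,\nu,\gamma'>0$ such that the following holds for fixed $r$ and large $S$. Put $K=\lceil S^{\gamma'}\rceil$, and suppose that
\begin{equation}\label{rigid}
|\sigma_i-\pi i/2|\le S^\nu\quad(i\le K),\qquad\im m_\Sigma(\ii\eta)\le2\quad(S/2\le\eta\le K).
\end{equation}
Consider the Gaussian pencils started at remaining time $S$ from $\Sigma$ and from ${\rm diag}(\pi i/2)_{i\le K}$, under their tilted measures. They can be coupled so that, with probability $1-S^{-c}$, the increments of $H^x$ up to $u_n$ agree within $S^{-c}$, and so do the functions $\exp((\wt L-H^x_{u_n})/2)$ on ${\rm box}_r$.
\end{proposition}

\begin{proof}
We first couple under $\P$. Both matrices are $S$-regular. By Lemmas \ref{l:det}(i) and \ref{l:up} we may replace $\Sigma$ by $\Sigma_K$, with error and failure probability $S^{-c\gamma'}$.

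Drive the singular values $\sigma_i,\sigma_i'$ of the two $K\times K$ matrices by the same Brownian motions, until the remaining time is $S'=S^{c'}$, with $c'$ small. After dividing space and time by $K$, these are two solutions of the symmetric Dyson dynamics of \cite[Section 4.2]{BCH} with $K$ in place of $N$. Both satisfy the weak local law assumed there, relative to the uniform distribution on $[-\pi/2,\pi/2]$. By \cite[Proposition 4.6]{BCH}, for any $\e>0$ and $\nu$ small enough, at the end of this period
\[
|\sigma_i-\sigma_i'|\le K^\e\,i\,\big(S^{-1/2}+\max(i,S)/K\big),
\]
with probability $1-\OO(K^{-p})$ for every $p$. During the period, $\max_i|\sigma_i-\sigma'_i|\le S^\nu$ by the maximum principle. Take $\nu\le c'/2$. By Lemmas \ref{l:ll} and \ref{l:h}(ii), the difference of the two processes $H^x$ has bracket $\OO(1/S')$ and drift $\OO(S'^{-1/2})$. So their increments agree within $S'^{-1/4}$, except with probability $\exp(-S^c)$.

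For the remaining time $S'$, diagonalize both matrices and use the same $B$ and $G$. Apply Lemma \ref{l:det}(i) with $\ell$ a large power of $S'$, and Lemma \ref{l:det}(ii) with $\|\Delta\|\le\ell S^{-1/3}$. If $c'$ is small, Lemma \ref{l:up} applies with $S'$ in place of $S$.

At each stage, the failure probability is small enough to absorb the moments of the tilting density over that stage. Outside the failure events, the two densities agree up to a factor $1+\OO(S^{-c})$. This yields the coupling of the tilted laws.
\end{proof}

\section{Barrier estimates}\label{s:ballot}

Let $\alpha=1/20$ and $\bar k=1+\min(\lfloor k\rfloor,n-\lfloor k\rfloor)$.

\subsection{Ballot estimates.}
\begin{lemma}\label{l:bm}
Let $\beta$ be a Brownian motion with drift $\lambda$ on $[k,n-j]$, started at $v$, with $k\le3n/4$ and $1\le j\le\delta n$. Consider the density of its endpoint at $w$, restricted to an event.

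(i) On $\{\max\beta\le A\}$, it is $\lesssim n^{-3/2}(A-v)(A-w)$. For fixed parameters it is asymptotic to $\sqrt{2/\pi}$ times this quantity.

(ii) On $\{\beta_i\le A+4\bar i^\alpha\text{ for all }i\}$, it is $\lesssim n^{-3/2}(|A|+|k|+j+|v|+|w|)^C$. Requiring also $\max\beta\ge b\ge1$ gains a factor $1/b$.

(iii) In (i), require also that $\beta_i\ge-2\bar i^{2\alpha}$ for some $i$ with $\bar i\ge b$. For fixed $A,k,j,v,w$, the density is then $\lesssim n^{-3/2}b^{-1/5}$.
\end{lemma}

\begin{proof}
The drift does not affect the bridges, and it changes the bound on the endpoint density by a constant only, as $\lambda^2n\to0$. Part (i) is the reflection principle. For (ii), the joint density of the maximum $h$, its time $l$ and the endpoint is a product of two first passage densities. Up to Gaussian factors, it is $(h-v)(h-w)(l-k)^{-3/2}(n-j-l)^{-3/2}$. On our event, $h\ge2|A|+C(|k|+j)$ forces $l$ to be at distance $\gtrsim h^{1/\alpha}$ from both ends. Integrating over $l$ gives $n^{-3/2}(h-v)(h-w)h^{-10}$. Smaller $h$ are covered by (i). For (iii), by (i) and the Markov property a given unit interval contributes $\lesssim n^{-3/2}\bar i^{6\alpha-3/2}$. Sum over the intervals.
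\end{proof}

We now pass to the pencil of Proposition \ref{p:pencil}. Let $\omega=(\sup_{{\rm cell}(x)}\wt L-H^x_{u_n})_+$, and define the finite measure
\[
\bQ(\cdot)=n^{3/2}\,\E_\Q\big[e^{2\omega};\ \Sigma\text{ is regular},\ V_n+\omega\ge y-2,\ \cdot\ \big].
\]
We claim that
\begin{equation}\label{PQ}
N^2\,\P(x\in\cE,\ \cdot\ )\lesssim e^{-2y}\bQ(\cdot)+\oo(1),\qquad N^2\,\P(\cB(x),\ \cdot\ )\asymp n^{3/2}\Q(\cB(x),\ \cdot\ ).
\end{equation}
Indeed, $N^2\,\rd\P/\rd\Q\asymp n^{3/2}e^{-2V_n}$. By Lemma \ref{l:up} on $\cO$, and by \eqref{eight} on $\cO^c$, the event that $L$ exceeds $\fm+y$ in the cell while $\wt L$ stays below $\fm+y-2$ has probability $\OO(N^{-2-c})$.

Let $\Q'$ be the version of $\Q$ in which $G$ is independent of the whole process $Y$. The measures $\Q$ and $\Q'$ agree on $\cS\vee\sigma(G)$. Put $\cB_{k,j}=\{V_i\le A+2\bar i^\alpha\text{ for }k\le i\le n-j\}$.

\begin{lemma}\label{l:master}
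Events of $\Q$-probability at most $n^{-10}$ have $\bQ$-measure $\OO(n^{-3})$. Next, let $k\le3n/4$, $\cD_0\in\cF^k$, and let $j$ be a level. Let $\cD$ be an event determined by $(\Sigma,B,G)$, such that $\Q'(\cD\,|\,\cF^{n-j})\le\e$ on $\cR_j$. Then
\[
\bQ(\cD_0\cap\cB_{k,j}\cap\cD)\lesssim(|A|+|y|+|k|+j)^C\,\Q(\cD_0)^{1/2}\big(\e^{1/3}+e^{-j}\big)+n^{-3}.
\]
If we also require $\max_{[k,n-j]}V\ge b$, then $\e^{1/3}$ can be replaced by $1/b$.
\end{lemma}

\begin{proof}
On $\cR_i$, Lemma \ref{l:h}(ii), the maximal inequalities used in Lemma \ref{l:up}, and \eqref{drift} give $\E_{\Q'}[e^{p\omega}|\cF^{n-i}]\le e^{C_pi}$. Decompose according to the smallest regular level and use \eqref{R} with the Cauchy--Schwarz inequality. The bound improves to a constant $C_p$. This proves the first claim.

By \eqref{hat}, we can replace $V$ by $\widehat V$, then $\Q$ by $\Q'$, and then $\widehat V$ by $V$. The cost is $\OO(n^{-3})$ and an increase of $2\bar i^\alpha$ to $3\bar i^\alpha$. Now split the space into $\cR_j$, the events $\cR_{2i}\setminus\cR_i$ for levels $i\ge j$, and the negligible event $\cR_{j_*}^c$. On $\cR_j$, H\"older's inequality gives
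\[
\E_{\Q'}\big[e^{2\omega};\ V_n+\omega\ge y-2,\ \cD\,\big|\,\cF^{n-j}\big]\lesssim\e^{1/3}\exp\big(-(y-V_{n-j}-Cj)_+\big).
\]
Up to scale $n-j$ we have $|V-\beta|\le1$, so we can integrate this with Lemma \ref{l:bm}(ii). On $\cR_{2i}\setminus\cR_i$ we argue in the same way at level $2i$, with the bound \eqref{R} in place of $\e$. These terms are summable and give $e^{-j}$. Finally, $\E_\Q[|V_k|^C;\cD_0]\lesssim(1+|k|)^C\Q(\cD_0)^{1/2}$ by \eqref{drift}.
\end{proof}

The same splitting, with Lemma \ref{l:bm}(i) and no pencil, shows that for fixed $A,y$ and $k\le3n/4$,
\begin{equation}\label{straight}
\Q(\cB(x)\cap\cR_j^c)\lesssim n^{-3/2}e^{-j},\qquad\P(\cB(x)\cap\cR_{j_*}\,|\,\cF^k)\lesssim N^{-2}J^x_{u_k}.
\end{equation}
Here $J^x=(A+1-V^x)e^{2H^x-2n}$, killed when $V^x$ exceeds $A$. In particular $\P(\cB(x))\lesssim N^{-2}$.

\subsection{Proof of Proposition \ref{p:barrier}.}
For each integer $k$ between a large constant and $n$, cover $\cK'$ by $\OO(e^{2k})$ closed boxes of width $e^{-k/2}$ and duration $e^{-k}$. In each box choose an earliest point of $\cK'$, called a center of scale $k$. Let $x_k$ be the center of the box containing $x$. Let $\cG$ be the event that $V^{x'}_k\le A_0+\bar k^\alpha$ for all $k$ and all centers $x'$ of scale $k$.

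\emph{Step 1: comparison with the centers.} Let
\[
\cC_k=\{V^x_i\le V_k^{x_k}+\bar k^\alpha\text{ for }k\le i\le(k+1)\wedge n\}.
\]
This event belongs to $\cF^{k+C}$. For $k\le n-j_*/16$, Lemma \ref{l:br}(iii) gives $\Q(\cC_k^c)\lesssim\exp(-c\bar k^\alpha)$.

For $k=n-j$ with $j\le j_*/16$, the point $x_k=(\zeta,\tau)$ is in the window. So we may replace $H^{x_k}$ by $\wt H^{x_k}$, at a cost $N^{-c}$. Consider this variable at the time $u_k^{x_k}$. As a function of $G$ it is $\OO(1)$-Lipschitz by Lemma \ref{l:h}(i), because $|\zeta|^2\lesssim e^j$. Moreover, for every $x'=(\zeta,\tau)$,
\begin{equation}\label{space}
\E_G\exp(2\wt H^{x'}_u)=\exp(2\wt H^{x''}_u),\qquad x''=(0,\tau+|\zeta|^2).
\end{equation}
Gaussian concentration and Lemma \ref{l:time} show that the pencil version of $\cC_k^c$ is an event $\cD$ as in Lemma \ref{l:master}, for a level in $[8j,16j]$ and $\e=C\exp(-cj^\alpha)$.

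\emph{Step 2: the worst scales.} Let $\cG(x,j)$ be the event that $V_k^{x_k}\le A_0+\bar k^\alpha$ for all $k<n-j$. Let $k_1$ be the last scale before $n/2$, and $n-j_1$ the first scale after $n/2$, at which $\cC_k$ fails. Values of $k_1$ or $j_1$ above $(\log n)^{2/\alpha}$ are negligible. On $\cG(x,j)$, the event $\cB_{k_1+C,\,j\vee j_1}$ holds with height $A_0$. Apply Lemma \ref{l:master} with $\cD_0=\cC_{k_1}^c$, and with $\cD=\cC^c_{n-j_1}$ if $j_1>j$. Summing over $k_1$ and $j_1$, we get for $j\le(\log n)^{2/\alpha}$
\begin{equation}\label{G}
\bQ(\cG(x,j))\lesssim(A_0+|y|+j)^C .
\end{equation}
For $j=0$, the part with $k_1\vee j_1\ge b$ is $\OO(\exp(-cb^\alpha))+\oo(1)$.

With \eqref{PQ}, this gives the second limit in the proposition. For the first, we may restrict to $\cB_{b,b}$ with height $A_0$, where $b$ is a large fixed level. If $\cB(x)$ then fails for a large $A$, one of four things happens: $V$ exceeds $A$ before scale $b$; it does so on $[b,n-b]$; it oscillates by $A/2$ after scale $n-b$; or $\omega\ge A-y-2$. By Lemma \ref{l:master}, as $A\to\infty$ these events have $\bQ$-measure at most $Cb^Ce^{-b}+\oo(1)$. Now let $b\to\infty$.

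\emph{Step 3: the probability of $\cG$.} Consider the first scale $k=n-j$ at which the barrier is violated. The probability that this happens at a given center $x$ is
\[
\lesssim e^{-2k+2\lambda k-2A_0-2\bar k^\alpha}\,\Q^x\big(\cG(x,j),\ V_k^x\ge0\big).
\]
If $k\le n/2$, then $e^{2\lambda k}\lesssim k^{3/2}$. Otherwise $e^{2\lambda k}\le n^{3/2}$, which is at most $\exp(\bar k^\alpha)$ when $j\ge(\log n)^{2/\alpha}$. For smaller $j$, note that $V_k\ge0$ implies $V_n\ge-C(j+1)$ with conditional probability at least $1/2$. So \eqref{G} with $y=-C(j+1)$ bounds the last factor by $Cn^{-3/2}(A_0+j)^C$. Summing over centers and scales gives $\P(\cG^c)\lesssim A_0^Ce^{-2A_0}$, which is small for large $A_0$. \qed

\subsection{Proof of Proposition \ref{p:intensity}.}
Let $\widehat g=tg_r/(N\rho)^2$, which is $g_r$ in microscopic units. Then
\[
\E[g_r\one_\cB\,|\,\cF^k]=\frac{\rho^2}t\,e^{2H_{u_k}-2n}\cdot n^{3/2}\,\E_\Q\big[e^{-2V_n}\widehat g\,\one_\cB\,\big|\,\cF^k\big].
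\]
The last integrand is bounded. We must find the limit of the second factor in ${\rm L}^1(\Q)$.

Fix a large level $j$. Let $S\sim e^j/2$ be the remaining time at scale $n-j$, and let $\e=S^{-c}$ with $c$ small. Let $\Theta$ be the product of $e^{-2V_n}\widehat g$ and the indicator of the constraints of $\cB$ on $[n-j,n]$. Define $\Theta^\pm$ by multiplying by $e^{\pm3\e}$ and moving every threshold by $\e$, in the direction that increases or decreases $\Theta$. The thresholds in the numerator and denominator of $\widehat g$ move in opposite directions, and we keep the denominator bounded below by a constant. The shapes of the cells vary by a factor $1+\oo(1)$ across ${\rm box}_r$, which changes volumes by $\oo(1)$ only.

We make four replacements.
\begin{enumerate}
\item By Proposition \ref{p:pencil}, we may compute $\widehat g$ from $\wt L$, at the cost of moving thresholds by $\oo(1)$.
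\item We may replace $\Q$ by $\Q'$. By \eqref{hat}, the barrier events for $V$ and $\widehat V$ essentially differ only if the maximum of $V$ over $[3n/4,n-j_*]$ is within $\log^2n$ of $A$. Together with the other constraints, this has probability $\oo(n^{-3/2})$. This follows from Lemma \ref{l:bm}(iii) if the maximum is below $A$, and from the joint density in its proof if it is above $A$. Irregular levels are discarded as in \eqref{straight}.
\item We may assume $\cR_j$, and that \eqref{rigid} holds at scale $n-j$. Indeed, apply Lemma \ref{l:ll} from a level $i$ with $K^4\le e^i\le K^8$. The Helffer--Sj\"ostrand formula turns its conclusion into \eqref{rigid}. So the failure probability is $\exp(-e^{cj})$, and by \eqref{straight} and Lemma \ref{l:master} the cost vanishes as $j\to\infty$.
\item Before scale $n-j$ we replace $V$ by $\beta$. After that scale we use the reference pencil of Proposition \ref{p:univ}.
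\end{enumerate}
Let $\phi^\pm(w)$ be the mean of $\Theta^\pm$ for the reference pencil when $V_{n-j}=w$. It is bounded, and by \eqref{drift} it decays exponentially for $w\le-Cj$. By Lemma \ref{l:bm}(i), the second factor is asymptotically between the two quantities
\[
(A-V_k)\,\one\{\max_{i\le k}V_i\le A\}\,c_j^\pm,\qquad c_j^\pm=\sqrt{2/\pi}\int_{-\infty}^A(A-w)\,\phi^\pm(w)\,\rd w,
\]
up to an error that tends to zero as $j\to\infty$. The failure of the coupling in the last replacement costs $\OO(j^CS^{-c})$.

For each realization of the reference pencil, $\Theta$ is built from monotone functions of $w$ and is supported in an interval of bounded length. So $\int(\Theta^+-\Theta^-)\rd w\lesssim\e$, and $c_j^+-c_j^-\lesssim j^C\e\to0$. The quantity being bounded does not depend on $j$. Hence $c_j^\pm$ converge to a common limit, and the claimed convergence holds.

This limit depends only on $r,A,y$. Translating $w$ by $y$ shows that it has the form $e^{-2y}c_r(A-y)$. The monotonicity is inherited from $g_r$ and $\cB$. \qed

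\subsection{Proof of Proposition \ref{p:sep}.}
The $k$-th shell of $x$ is the set of $x'$ with $u_n^{x'}\ge u_n^x$ and $e^{-k-1}\le d(x,x')^2\le e^{-k}$. By symmetry it is enough to integrate over the shells. Let $b$ be large. Define $\cB'(x)$ by adding two conditions to $\cB(x)$:
\begin{itemize}
\item $V_k\le-\bar k^{2\alpha}$ whenever $\bar k\ge b$;
\item for integers $k=n-j$ with $b\le j\le j_*/16$, we have $e^{2k}\int_{\rm shell}\exp(2H^{x''}_{u_n}-2H^x_{u_k})\,\rd x'\le\exp(j^\alpha)$, with $x''$ as in \eqref{space}.
\end{itemize}
Then $N^2\P(\cB\setminus\cB')\le\e$ for large $b$. For the first condition, use \eqref{straight} and Lemma \ref{l:bm}(iii). For the second, use Lemma \ref{l:time}, Markov's inequality and Lemma \ref{l:master}.

Let $P(x,x')=N^4\P(\cB'(x)\cap\cB(x'))$. Shells with $k\ge n-b$ have volume $\OO(N^{-2})$, so they contribute $\OO(1)$. They lie inside ${\rm box}_r(x)$ for large $r$. The other shells fall into three ranges.

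\emph{Short distances: $k=n-j$ with $b\le j\le j_*/16$.} On $\cB(x')$ we have $H^{x'}\ge\fm-C$ at time $u_n^{x'}$. Use \eqref{PQ}, replace $H^{x'}$ by $\wt H^{x'}$, and pass to $\Q'$, keeping only the $\cS$-measurable conditions and the barrier for $\widehat V$. The failure of the pencil coupling costs $N^{-c}$ after integration, because $\gamma$ is large. The exceptional event in \eqref{hat} can be removed from $\cB'(x)$ beforehand, at a cost $\oo(1)$.

Apply Markov's inequality over $G$ and over the times after $u_n^x$. By \eqref{space}, the shell contributes at most a constant times
\[
n^{3/2}\,\E_\Q\Big[e^{2V_k}\,e^{2k}\int_{\rm shell}\exp\big(2H^{x''}_{u_n}-2H^x_{u_k}\big)\rd x';\text{ the retained conditions}\Big]\lesssim\exp(-2j^{2\alpha}+j^\alpha).
\]
Here we used that the barrier event for $\widehat V$, raised by $\log^2n$ on $[3n/4,n-j_*]$, has probability $\OO(n^{-3/2})$, as in the second replacement above.

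\emph{Intermediate distances: $\sqrt n\le k\le n-j_*/16$.} The process $\exp(2H^x+2H^{x'}-4\langle H^x,H^{x'}\rangle)$ is a martingale. Markov's inequality and Lemma \ref{l:br}(ii), (iii) give
\[
P(x,x')\lesssim n^3\,\E_\Q\big[\exp(2H^{x'}_{u_k}-2n);\ V_k\le-\bar k^{2\alpha}\big]\lesssim n^3e^{2k}\exp(-2\bar k^{2\alpha}).
\]
Here and below we restrict to the event of Lemma \ref{l:br}. These shells contribute $\oo(1)$ in total. Without the condition on $V_k$, the same bound shows that pairs with $k\le\sqrt n$ and $t'-t\le N^{-1/2}$ are negligible.

\emph{Long distances: $k\le\sqrt n$ and $t'-t\ge N^{-1/2}$.} At time $u_n^x$, the point $x'$ is at a scale below $n/2+C$. So \eqref{straight} bounds the conditional probability of $\cB(x')$ by $CN^{-2}J^{x'}_{u_n}$. Between $u^x_{2n/3}$ and $u_n^x$, the bracket of $H^{x'}$ is $\OO(N^{-1/6})$. Hence $J^{x'}_{u_n}\lesssim J^{x'}_{u_{2n/3}}$ with very high probability. Applying \eqref{straight} to $x$, we find
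\[
P(x,x')\lesssim\E\big[J^x_{u_{2n/3}}J^{x'}_{u_{2n/3}};\ V_k\le-\bar k^{2\alpha}\big],
\]
where the condition on $V_k$ is absent if $\bar k<b$.

By It\^o's formula, the drift of $J^x$ is $e^{2H-2n}((1-\lambda)\rd k-\rd\langle H\rangle)$. Also $|\rd\langle J^x,J^{x'}\rangle|\le4J^xJ^{x'}|\rd\langle H^x,H^{x'}\rangle|$. By Lemma \ref{l:br}(i), (ii), after $u_k$ the product $J^xJ^{x'}$ is a supermartingale up to a bounded factor. With Lemma \ref{l:br}(iii),
\[
P(x,x')\lesssim\E\big[J^x_{u_k}J^{x'}_{u_k};\ V_k\le-\bar k^{2\alpha}\big]\lesssim e^{2k}\exp(-\bar k^{2\alpha})\quad(\bar k\ge b),\qquad P(x,x')\lesssim1\quad(\bar k<b).
\]

The bounds for the three ranges are summable over the shells. Shells with bounded $n-k$ are excluded by $x'\notin{\rm box}_r(x)$. In a shell with bounded $k$, the volume of $\{|t-t'|\le1/r\}$ tends to zero. This proves the claims about the double integral.

\emph{The lower bound.} Fix $A_1$ large and then a large level $j$. By Lemma \ref{l:bm}(i) and the bound on irregular levels in \eqref{straight}, the event $\cR_j\cap\{\max_{k\le n-j}V_k\le A_1,\ |V_{n-j}|\le1\}$ has $\Q$-probability $\gtrsim n^{-3/2}$. So its $\P$-probability is $\gtrsim N^{-2}$. Given this event, Lemma \ref{l:h}(ii) and the Paley--Zygmund inequality show that $L(x)\ge H_{u_{n-j}}-1>\fm-j-3$ with probability at least $e^{-Cj}$. Take $y=-j-3$. For $A$ large, \eqref{drift} shows that the remaining constraints of $\cB(x)$ fail with less than half this probability. \qed

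\appendix
\section{A chain of four resolvents}

Let $F=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\Phi_p=\|\Lambda_\eta^{1/2}F\Lambda_\eta^{1/2}\|_p$. In terms of the singular value decomposition of $Y_u-z$, this is the Schatten norm of $(\Sigma^2+\eta^2)^{-1/4}U_1^*U_2(\Sigma^2+\eta^2)^{-1/4}$. We use the characteristic flow for resolvent chains, as in \cite{CEX}.

\begin{lemma}\label{l:chain}
For $z$ in the bulk at time $u$ and $N^{-1+\e}\le\eta\lesssim1$, we have $\Phi_2^2\prec N$. If $u-1\gtrsim1$, we also have $\Phi_4^4\prec N/\eta$.
\end{lemma}

\begin{proof}
For $\Phi_2$, use (d) and $\Tr\Lambda_\eta\prec N$ when both indices are below $cN$, and the unitarity of $U_1^*U_2$ otherwise.

For $\Phi_4$, follow the characteristics $\dot\eta=-\im m^z(\ii\eta)\asymp-1$ that end, at the given time, between $N^{-1+\e}$ and a large constant. They satisfy $\eta\asymp1$ at time $1$, and as long as $z$ is not in the bulk. In that regime all bounds below are trivial. Let $\kappa=N^{\e'}$ with $\e'$ small. Stop when $\Phi_4^4$ first reaches $\kappa N/\eta$ on one of these characteristics.

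Consider $\mathsf T=\Tr\sG_1F\sG_2F^*\sG_3F\sG_4F^*$, where $\sG_i=\sG(\pm\ii\eta_i)$ along four characteristics, and let $\eta=\min\eta_i$. Each $\sG_i$ equals $\Lambda_\eta^{1/2}P\Lambda_\eta^{1/2}$ with $\|P\|\le1$. The two block projections $E$ commute with $\Lambda_\eta$, so $\sG_iE\sG_j$ has the same form with $\|P\|\le1/\eta$. It\^o's formula for $\mathsf T$ produces three kinds of terms.

First, the martingale has bracket at rate $\lesssim\Phi_8^8/(N\eta^2)\le\Phi_4^8/(N\eta^2)$. So it is $\prec\kappa(N/\eta)(N\eta)^{-1/2}$.

Second, there are the products of $\frac1{2N}\Tr\sG_i-m^z(\pm\ii\eta_i)$ with a chain in which $\sG_i$ is squared. By (a), they integrate to $\prec\kappa(N/\eta)(N\eta)^{-1}$.

Third, there are terms equal to $1/N$ times a product of two traces. Each trace contains one factor $\sG_jE\sG_i$, and they contain $a$ and $4-a$ of the factors $F,F^*$, with $1\le a\le3$. A trace with $a=2$ is at most $\Phi_2^2/\eta\prec N/\eta$. A trace with $a=3$ is at most $\Phi_2\Phi_4^2/\eta$. A trace with $a=1$ involves only the diagonal overlaps, and by (d) it is $\prec N+\sqrt N/\eta$. So these terms integrate to
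\[
\prec N/\eta+(\sqrt N+1/\eta)\sqrt{\kappa N/\eta}\lesssim\sqrt\kappa\,N/\eta .
\]

Thus $\mathsf T\prec\sqrt\kappa N/\eta$ up to the stopping time, simultaneously for all characteristics by a grid argument. Finally, $\Lambda_\eta$ is bounded by a constant times a sum of $\OO(\log N)$ matrices $\im\sG(\ii2^l\eta)$. Hence $\Phi_4^4\lesssim(\log N)^4\max|\mathsf T|\prec\sqrt\kappa N/\eta$. With very high probability the stopping time is therefore not reached.
\end{proof}

\end{document}
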